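\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{algorithm,algorithmic}
\usepackage{enumitem,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\reals}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\inner}[1]{\langle #1\rangle}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\Center}{\mathsf{Center}}
\newcommand{\Peel}{\mathsf{Peel}}
\newcommand{\Recenter}{\mathsf{Recenter}}
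\DeclareMathOperator{\sabs}{sabs}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\diag}{diag}

\title{Row-Adaptive Smoothing for $\ell_\infty$ Regression\\ in $\tO\bigl((d/\eps)^{1/3}\bigr)$ Linear System Solves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that $\ell_\infty$ regression in $d$ variables can be solved to relative error $\eps$ with $\tO(d^{1/3}\eps^{-1/3})$ weighted least-squares solves. Bullins and Peng obtained the dependence $\eps^{-4/5}$ in 2019, and later work brought the bound down to $\tO(d^{1/3}\eps^{-2/3})$. Our result halves the last exponent of $1/\eps$ and keeps that of $d$. It extends the range in which the $\tO(\sqrt d)$ interior-point bound can be beaten from $\eps\gg d^{-1/4}$ to $\eps\gg d^{-1/2}$. We obtain the same cube-root dependence for $\ell_1$-SVM.

The method gives each row its own smoothing parameter, proportional to the slack of that row at a well-centered point. In the resulting metric the optimum lies at distance $\tO(\sqrt{d/\eps})$, where uniform smoothing gives $\tO(\sqrt d/\eps)$. We show that ball acceleration can maintain both the centered point and the metric as the error decreases.
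\end{abstract}

\section{Introduction}
A standard way to minimize a non-smooth convex function is to smooth it at the scale of the target error $\eps$ and then run an accelerated method. For $\ell_\infty$ regression, $\min_x\norm{\bA x-b}_\infty$ with $\bA\in\reals^{m\times d}$, progress along this route has come from stronger forms of acceleration. First-order acceleration needs a number of iterations proportional to $\eps^{-1}$ \cite{Nes05}. Bullins and Peng \cite{BP19} allowed each iteration to solve linear systems in $\bA^\top\bD\bA$, for diagonal $\bD$, and reached $\eps^{-4/5}$ with a third-order method. Carmon et al.\ \cite{CJJ20} reached $\eps^{-2/3}$ by accelerating an oracle that minimizes over small balls, and proved that their acceleration is optimal for that oracle. Jambulapati, Liu and Sidford \cite{JLS22} then obtained $\tO(d^{1/3}\eps^{-2/3})$ solves for relative error $\eps$. To our knowledge this has remained the best bound for moderate accuracy; see \cite{ENV25,MP26}.

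In this paper we keep the acceleration and change the smoothing. A row with slack $\sigma_i$ at the current point still has slack $\Omega(\sigma_i)$ after we move most of the way to the optimum. If we only want to halve the error, we can therefore smooth that row at a scale close to $\sigma_i$, which may be much larger than $\eps$.

The key observation is that this pays off when the current point is centered. Normalize the optimal value to $1$, and consider the ratios between the slacks at the optimum and the current slacks. We can keep every ratio below $\tO(1/\eps)$. At an analytic center, their \emph{average} is $O(1)$. Their mean square is thus $\tO(1/\eps)$, against $1/\eps^2$ under uniform smoothing, and the cost of ball acceleration is the cube root of the squared distance. This leads to our main result.

\begin{theorem}\label{thm:linf}
Let $f(x)=\norm{\bA x-b}_\infty$, where $b\in\reals^m$, $\bA\in\reals^{m\times d}$ and $\bA^\top\bA\succ0$. Let $x^*$ be a minimizer of $f$, and let $p\in(0,1/2)$. There are randomized methods with the following guarantees, each holding with probability at least $1-p$.
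\begin{enumerate}[label=(\alph*)]
\item Given $x_0$, a bound $B\ge\norm{\bA(x_0-x^*)}_\infty$ and $\eps\in(0,B]$, the first outputs $x$ with $f(x)-f(x^*)\le\eps$ in
\[
O\left(\left(\frac{dB}{\eps}\right)^{1/3}\log^{O(1)}\frac{mB}{\eps p}\right)\ \text{iterations.}
\]
\item Given $\eps\in(0,1]$, the second outputs $x$ with $f(x)\le(1+\eps)f(x^*)$ in
\[
O\left(\left(\frac{d}{\eps}\right)^{1/3}\log^{O(1)}\frac{m}{\eps p}\right)\ \text{iterations.}
\]
\end{enumerate}
Each iteration solves one linear system in $\bA^\top\bD\bA$, for a positive diagonal $\bD$, and performs $O(\mathrm{nnz}(\bA)+m)$ further operations.
\end{theorem}

Table~\ref{tab} compares part (b) with earlier bounds. For $\eps=d^{-c}$ with any fixed $0<c<1/2$, it improves on all of them by a polynomial factor. At $\eps=d^{-1/4}$, for example, the count drops from $\tO(d^{1/2})$ to $\tO(d^{5/12})$.

\begin{table}[h]
\centering
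\begin{tabular}{ll}
\hline
Method & Linear system solves\\
\hline
Bullins and Peng \cite{BP19} & $m^{2/5}\eps^{-4/5}$\\
Carmon et al.\ \cite{CJJ20} & $m^{1/3}\eps^{-2/3}$\\
Jambulapati, Liu and Sidford \cite{JLS22} & $d^{1/3}\eps^{-2/3}$\\
Lee and Sidford \cite{LS19} & $d^{1/2}$\\
Theorem~\ref{thm:linf} & $d^{1/3}\eps^{-1/3}$\\
\hline
\end{tabular}
\caption{Bounds for relative error $\eps$, without logarithmic factors. The first two rows start from the least-squares solution, for which $\norm{x_0-x^*}_{\bA^\top\bA}\le\sqrt m\,f(x^*)$.}\label{tab}
\end{table}

The argument covers sums of absolute values and hinge functions in general. In particular, it applies to $\ell_1$-SVM, the second problem for which \cite{BP19} proved an $\eps^{-4/5}$ rate.

\begin{theorem}\label{thm:svm}
Let $f(x)=\lambda\norm{x}_1+\frac1m\sum_{i=1}^m\max\{0,1-b_i\inner{a_i,x}\}$ with $\lambda>0$, let $\bQ\in\reals^{m\times d}$ have rows $b_ia_i^\top$, and let $x^*$ be a minimizer of $f$. Given $B\ge1+\norm{\bQ x^*}_\infty+\lambda d\norm{x^*}_\infty$, $\eps\in(0,1]$ and $p\in(0,1/2)$, a randomized method outputs $x$ with $f(x)-f(x^*)\le\eps$, with probability at least $1-p$, in
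\[
O\left(\left(\frac{dB}{\eps}\right)^{1/3}\log^{O(1)}\frac{m+d}{\eps p}\right)
\]
iterations. Each iteration solves one linear system in $\bQ^\top\bD\bQ+\bD'$, for positive diagonal $\bD$ and $\bD'$, and performs $O(\mathrm{nnz}(\bQ)+m+d)$ further operations.
\end{theorem}

The improvement has two limits. For $\eps\ll d^{-1/2}$, the interior-point bound remains better than Theorem~\ref{thm:linf}(b). Also, the additive bounds of \cite{BP19,CJJ20} depend polynomially only on $\norm{x_0-x^*}_{\bA^\top\bA}/\eps$, and we do not improve the exponent $2/3$ in terms of that ratio alone. Up to logarithms, Theorem~\ref{thm:linf}(a) is smaller than the bound of \cite{CJJ20} when $\eps<\norm{x_0-x^*}_{\bA^\top\bA}^2/(dB)$.

\subsection{Related work}
\paragraph{Smoothing:} The use of softmax together with acceleration goes back to Nesterov \cite{Nes05}, who also combined it with ellipsoidal rounding \cite{Nes08}. We use the same soft absolute value as \cite{BP19}. Separate penalty parameters for separate constraints appear in the exponential method of multipliers \cite{TB93}.

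\paragraph{Ball acceleration:} Our inner solver is the method of Carmon et al.\ \cite{CJJ20}, used as a black box. It builds on the scheme of Monteiro and Svaiter \cite{MS13} and applies to quasi-self-concordant functions, a class introduced by Bach \cite{Bach10}. The lower bound of \cite{CJJ20} concerns balls in one fixed norm. It does not apply here, because we change the norm using the rows of the matrix.

\paragraph{$\ell_\infty$ regression:} The exponent $1/3$ in the dimension originates in the maximum flow algorithm of Christiano et al.\ \cite{CKMST11}, and was carried over to regression in \cite{CMMP13,EV19}. The closest work to ours is \cite{JLS22}. It replaces $m$ by $d$ by running ball acceleration in a norm given by $\ell_\infty$ Lewis weight overestimates \cite{CCLY19}. We take from it the idea of choosing row weights of total mass $\tO(d)$. More recent papers give a simpler reweighting method with $\tO(d^{1/3}/\eps+1/\eps^2)$ solves \cite{ENV25}, reduce the amortized cost of a solve \cite{AJK24}, and extend the $d^{1/3}\eps^{-2/3}$ bound to groups of rows \cite{MP26}.

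\paragraph{Interior-point methods:} The bound on the average slack ratio at an analytic center is classical \cite{Son86,Ren88}, and Lemma~\ref{lem:center} is a smoothed version of it. Lee and Sidford \cite{LS19} follow a weighted central path in $\tO(\sqrt d)$ short steps. For unit-capacity flows, longer steps have been obtained by changing weights and solving harder subproblems \cite{Mad13,KLS20}. Our method may be viewed as taking a logarithmic number of very long steps.

\paragraph{Rounding and leverage scores:} A convex body in $\reals^d$ with Minkowski asymmetry $s$ lies between an ellipsoid and its dilation by $\sqrt{ds}$. This was conjectured by Belloni and Freund \cite{BF08} and proved by Xiong and Freund \cite{XF26}; see also \cite{BK15}. Our radius $\tO(\sqrt{d/\eps})$ has this form with $s\approx1/\eps$. We do not use their theorem, since we must find the ellipsoid within our budget of solves. Our construction uses the leverage score estimator of Spielman and Srivastava \cite{SS11}, and resembles the repeated halving used in row sampling \cite{CLMMPS15}.

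\subsection{Our contributions}
The proof has two new components.
\begin{enumerate}
\item We give an unconstrained, quasi-self-concordant centering problem. One solution of it reduces the error by a constant factor and also produces slacks that control the distance to the optimum, on average over any prescribed set of rows.
\item We replace $m$ by $d$ by alternating centering with the removal of rows of small leverage. Lewis weights do not apply directly, because the weights depend on the slacks and the centered slacks depend on the weights. Our procedure needs no such fixed point and ends after $O(\log m)$ rounds.
\end{enumerate}
Together they give Theorem~\ref{thm:general}, from which both theorems above follow. We also show that the radius $\sqrt{d/\eps}$ is the best possible for ellipsoids inside the set of $\eps$-approximate solutions (Proposition~\ref{prop:sharp}).

\section{Setup}\label{sec:setup}
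Absolute values of vectors and inequalities between vectors are coordinatewise. We write $[n]=\{1,\dots,n\}$, and $\norm{v}_\bM=\sqrt{v^\top\bM v}$ for $\bM\succ0$. For a nonempty $S\subseteq[n]$ and a positive $\tau\in\reals^n$, we use the seminorm
\[
\norm{v}_{S,\tau}=\Bigl(\frac1{|S|}\sum_{i\in S}\frac{v_i^2}{\tau_i^2}\Bigr)^{1/2}.
\]
The notation $\tO$ hides the logarithmic factors displayed in the relevant theorem. As in \cite{JLS22}, linear systems are solved exactly. We work in real arithmetic, with $\exp$ and $\log$ at unit cost.

We study objectives that, up to an additive constant, have the form
\begin{equation}\label{eq:F}
F(x)=\inner{g,x}+\norm{r(x)}_1,\qquad r(x)=\bC x-w,
\end{equation}
where $\bC\in\reals^{n\times d}$ has rows $c_i^\top$ and rank $d$. We assume that $F$ has a minimizer $x^*$, and let $F^*=F(x^*)$. An \emph{iteration} consists of one solve in $\bC^\top\bD\bC$, for a positive diagonal $\bD$, and $O(\mathrm{nnz}(\bC)+n)$ further operations.

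An \emph{envelope} is a pair $(x,\sigma)$ with $\sigma>0$ and $\sigma\ge|r(x)|$. Its \emph{gap} is
\[
\gap(x,\sigma)=\inner{g,x}+\sum_{i=1}^n\sigma_i-F^*\ \ge\ F(x)-F^*.
\]
Envelopes form a convex set, and the gap is affine. The entries of $\sigma$ play the role of the slacks.

Until Theorem~\ref{thm:general}, we assume that we are given an envelope $(x_0,u)$ and a number $\Delta>0$ such that
\begin{equation}\label{eq:assume}
\gap(x_0,u)\le\Delta,\qquad\text{and}\qquad |r(x)|\le5u\ \text{ whenever }F(x)\le F^*+\Delta.
\end{equation}
We fix a target error $\eps\in(0,\Delta]$ and set
\begin{equation}\label{eq:params}
\theta=\frac1{24},\quad U=5\norm{u}_1+\Delta,\quad \gamma=\frac{\theta}{1+\log(U/\eps)},\quad \bar J=1+\log_2n,\quad R=\frac{128}{\gamma}\sqrt{\frac{\bar J^3d\Delta}{\eps}}.
\end{equation}
Thus $\gamma\le\theta$, $1/\gamma=\tO(1)$ and $1\le R=\tO(\sqrt{d\Delta/\eps})$. The algorithm maintains the following object.

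\begin{definition}\label{def:round}
Let $0<\delta\le\Delta$. A \emph{$\delta$-rounding} is a triple $(\bar x,\sigma,\bM)$, where $\bM=\bC^\top\bD\bC$ is represented by a positive diagonal $\bD$, such that:
\begin{enumerate}[label=(R\arabic*),leftmargin=3.5em]
\item $(\bar x,\sigma)$ is an envelope with gap at most $\delta$;
\item $\sigma\ge\frac{\delta}{2\Delta}u$;
\item $c_i^\top\bM^{-1}c_i\le\sigma_i^2$ for all $i$, or equivalently $|\inner{c_i,v}|\le\sigma_i\norm{v}_\bM$ for all $i$ and $v$;
\item $\norm{\bar x-x^*}_\bM\le R$.
\end{enumerate}
\end{definition}

Finally, a thrice-differentiable convex function $\Phi$ is \emph{$K$-quasi-self-concordant} ($K$-QSC) with respect to $\norm{\cdot}_\bM$ if, for all $x,v,v'$,
\[
|\nabla^3\Phi(x)[v,v,v']|\le K\norm{v'}_\bM\,\nabla^2\Phi(x)[v,v].
\]

\section{Row-adaptive softmax approximation}\label{sec:smooth}
Throughout this section we fix a $\delta$-rounding $(\bar x,\sigma,\bM)$ with $\eps\le\delta\le\Delta$. Proofs not given in the main text are in Appendix~\ref{app}.

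\subsection{Smoothing at the scale of the slack}
For $\mu>0$, the softmax of $t$ and $-t$ is
\[
\sabs_\mu(t)=\mu\log\bigl(e^{t/\mu}+e^{-t/\mu}\bigr)=|t|+\mu\log\bigl(1+e^{-2|t|/\mu}\bigr).
\]
Its derivative is $\tanh(t/\mu)$ and its minimum is $\mu\log2$, which gives the following.

\begin{fact}\label{fact:sabs}
The function $\sabs_\mu$ is convex, even and $1$-Lipschitz, and $\sabs_\mu(t)\ge\max\{|t|,\mu/2\}$. If $|t|\le s$, then $\sabs_\mu(t)\le\sabs_\mu(s)\le s+\mu e^{-2s/\mu}$.
\end{fact}

We smooth row $i$ with parameter $\gamma\sigma_i$ and add a weak regularizer:
\begin{equation}\label{eq:G}
h_i(x)=\sabs_{\gamma\sigma_i}(r_i(x)),\qquad G(x)=\inner{g,x}+\sum_{i=1}^nh_i(x)+\frac{\theta\delta}{R^2}\norm{x-\bar x}_\bM^2.
\end{equation}
The function $G$ is convex and $G\ge F$. It need not approximate $F$ well everywhere, and $G(x^*)-F^*$ can be much larger than $\delta$. It is, however, accurate at a point slightly short of $x^*$.

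\begin{lemma}\label{lem:approx}
Let $y=\theta\bar x+(1-\theta)x^*$. Then $G(y)\le F^*+3\theta\delta$ and $G(\bar x)\le F^*+25\theta\delta$. Moreover, $\norm{\sigma}_1\le U$.
\end{lemma}

\subsection{Centering}
By Lemma~\ref{lem:approx}, minimizing $G$ would reduce the error. To prepare for the next step we also want large slacks, so we reward them logarithmically. For a nonempty $S\subseteq[n]$, define
\begin{equation}\label{eq:Phi}
\Phi_S(x)=G(x)-\nu\sum_{i\in S}\log\bigl(h_i(x)+\nu\bigr),\qquad\nu=\frac{\theta\delta}{|S|}.
\end{equation}
The shift by $\nu$ inside the logarithm makes $s\mapsto s-\nu\log(s+\nu)$ increasing on $s>0$, which keeps $\Phi_S$ convex.

\begin{lemma}\label{lem:qsc}
The function $\Phi_S$ is $(8/\gamma)$-QSC with respect to $\norm{\cdot}_\bM$, and for all $x$,
\[
\frac{2\theta\delta}{R^2}\bM\preceq\nabla^2\Phi_S(x)\preceq\frac{4U}{\gamma}\bM.
\]
\end{lemma}

Let $\Center(S)$ be the procedure that finds a point $z$ with
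\begin{equation}\label{eq:zeta}
\Phi_S(z)\le\min_x\Phi_S(x)+\zeta,\qquad\zeta=\frac{\theta\delta\gamma^2}{16R^2},
\end{equation}
and returns $(z,\tau)$, where $\tau_i=h_i(z)+\nu$ for $i\in S$ and $\tau_i=h_i(z)$ otherwise.

\begin{lemma}\label{lem:center}
The minimizer of $\Phi_S$ is within distance $2R$ of $\bar x$ in $\norm{\cdot}_\bM$. The output $(z,\tau)$ of $\Center(S)$ satisfies:
\begin{enumerate}[label=(\alph*)]
\item $G(z)\le F^*+5\theta\delta$, and $(z,\tau)$ is an envelope with gap at most $\delta/4$;
\item $\tau\ge\frac{\gamma\delta}{4\Delta}u$;
\item for every $x\in\reals^d$, $\displaystyle\frac1{|S|}\sum_{i\in S}\frac{|r_i(x)|}{\tau_i}\le2+\frac{2(G(x)-F^*)}{\theta\delta}$.
\end{enumerate}
\end{lemma}

Part (b) controls the largest of the ratios $|r_i(x)|/\tau_i$, and part (c) controls their average. Multiplying the two gives the estimate responsible for our rate: the mean square is linear, and not quadratic, in $\Delta/\delta$.

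\begin{corollary}\label{cor:moment}
Let $(z,\tau)$ be the output of $\Center(S)$. If $x=x^*$, or if $G(x)\le F^*+5\theta\delta$, then
\[
\norm{r(x)}_{S,\tau}^2\le\frac{240\Delta}{\gamma\delta}.
\]
\end{corollary}
\begin{proof}
In both cases $F(x)\le F^*+\Delta$. By \eqref{eq:assume} and Lemma~\ref{lem:center}(b), each ratio $|r_i(x)|/\tau_i$ is at most $20\Delta/(\gamma\delta)$. It remains to show that their average over $S$ is at most $12$.

If $G(x)\le F^*+5\theta\delta$, this is Lemma~\ref{lem:center}(c). For $x^*$, Lemmas~\ref{lem:approx} and~\ref{lem:center}(c) bound the average by $8$ at $y$ and by $52$ at $\bar x$. Since $r(x^*)=(r(y)-\theta r(\bar x))/(1-\theta)$, the average at $x^*$ is at most $(8+52\theta)/(1-\theta)=244/23<12$.
\end{proof}

\section{Acceleration with recentering}
We implement $\Center$ with the following result. It is Corollary 12 of \cite{CJJ20}, applied to the matrix $\bM^{1/2}$ and the function $v\mapsto\Phi(\bM^{-1/2}v)$, with the initial error bounded by $L\rho^2/2$. The method itself works with $\Phi$ and $\bM$ and never forms the square root.

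\begin{theorem}[\cite{CJJ20}, Corollary 12]\label{thm:ball}
Let $\bM\succ0$, and let $\Phi$ be $K$-QSC with respect to $\norm{\cdot}_\bM$, with $0\prec\nabla^2\Phi\preceq L\bM$. Suppose that $\Phi$ has a minimizer within $\norm{\cdot}_\bM$-distance $\rho$ of a given point, that $K\rho\ge1$, and that $0<\zeta\le L\rho^2/4$. Then a deterministic method finds $z$ with $\Phi(z)\le\min\Phi+\zeta$ using
\[
O\bigl((K\rho)^{2/3}\log^4(KL\rho^3/\zeta)\bigr)
\]
gradient evaluations, vector operations, and products with or solves in the matrices $\bM$ and $\nabla^2\Phi(x)+\eta\bM$, where $x\in\reals^d$ and $\eta\ge0$.
\end{theorem}

\begin{corollary}\label{cor:cost}
Given a $\delta$-rounding with $\eps\le\delta\le\Delta$, a call to $\Center(S)$ takes $\tO((d\Delta/\eps)^{1/3})$ iterations.
\end{corollary}
\begin{proof}
By Lemmas~\ref{lem:qsc} and~\ref{lem:center}, Theorem~\ref{thm:ball} applies from the point $\bar x$ with $K=8/\gamma$, $L=4U/\gamma$, $\rho=2R$ and $\zeta$ as in \eqref{eq:zeta}. Here $K\rho=\tO(\sqrt{d\Delta/\eps})$ and $\log(KL\rho^3/\zeta)=O(\log(2nU/\eps))$. Apart from a linear term and the regularizer, $\Phi_S$ is a sum of convex univariate functions of the $r_i(x)$. Hence every matrix involved has the form $\bC^\top\bD\bC$ with $\bD$ positive diagonal.
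\end{proof}

\subsection{Building the metric}
After centering on $S$, give each row $i\in S$ the weight $4d/(|S|\tau_i^2)$. Leverage scores sum to $d$, so at least half of these rows then satisfy the inequality in (R3), with $\tau_i$ in place of $\sigma_i$. Algorithm~\ref{alg:peel} sets those rows aside and centers again on the rest. Later rounds only add to the matrix, so they preserve the inequalities already obtained.

\begin{algorithm}[h]
\caption{$\Peel(\mathcal P)$}\label{alg:peel}
\begin{algorithmic}
\STATE {\bfseries Input:} a procedure $\mathcal P$ that maps a nonempty $S\subseteq[n]$ to an envelope.
\STATE $S_1=[n]$, $\bN_0=0$.
\FOR{$j=1,2,\dots$, as long as $S_j\neq\emptyset$}
\STATE $(z^j,\tau^j)=\mathcal P(S_j)$
\STATE $\bN_j=\bN_{j-1}+\frac{4d}{|S_j|}\sum_{i\in S_j}c_ic_i^\top/(\tau^j_i)^2$
\STATE For $i\in S_j$, compute $\tilde\beta_i\in[\beta_i,2\beta_i]$ by sketching, where $\beta_i=c_i^\top\bN_j^{-1}c_i/(\tau_i^j)^2$.
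\STATE $S_{j+1}=\{i\in S_j:\tilde\beta_i>1\}$
\ENDFOR
\RETURN the envelopes $(z^j,\tau^j)_{j\le J}$ and $\bN=\bN_J$, where $J$ is the number of rounds.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:peel}
Let $p'\in(0,1/2)$. Apart from its calls to $\mathcal P$, Algorithm~\ref{alg:peel} can be implemented in $O(\bar J\log(n/p'))$ iterations so that, with probability at least $1-p'$:
\begin{enumerate}[label=(\alph*)]
\item $J\le\bar J$, and $\bN=\bC^\top\bD\bC$ for a positive diagonal $\bD$;
\item every $i\in[n]$ has a round $j\le J$ with $c_i^\top\bN^{-1}c_i\le(\tau_i^j)^2$;
\item $\norm{v}_\bN^2=4d\sum_{j=1}^J\norm{\bC v}_{S_j,\tau^j}^2$ for all $v\in\reals^d$.
\end{enumerate}
\end{lemma}

Different rows obtain their slack at different centers. Averaging the $J$ envelopes serves all rows at once, and loses only a factor $J$. We also mix in a small multiple of the initial envelope to maintain (R2). The full method is Algorithm~\ref{alg:main}.

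\begin{algorithm}[h]
\caption{$\Recenter$}\label{alg:main}
\begin{algorithmic}
\STATE {\bfseries Input:} $(x_0,u)$ and $\Delta$ satisfying \eqref{eq:assume}, and $\eps\in(0,\Delta]$.
\STATE Obtain $\bN$ by running $\Peel$ with the procedure that always returns $(x_0,u)$.
\STATE $(\bar x,\sigma,\bM)\gets(x_0,u,\bN)$, \quad $\delta\gets\Delta$
\WHILE{$\delta>\eps$}
\STATE Obtain $(z^j,\tau^j)_{j\le J}$ and $\bN$ from $\Peel(\Center)$. All calls use the current $(\bar x,\sigma,\bM)$ and $\delta$.
\STATE $(\bar x,\sigma)\gets\alpha(x_0,u)+\frac{1-\alpha}{J}\sum_{j=1}^J(z^j,\tau^j)$, \quad where $\alpha=\delta/(4\Delta)$
\STATE $\bM\gets4J^2\bN$, \quad $\delta\gets\delta/2$
\ENDWHILE
\RETURN $\bar x$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:halve}
Suppose that the conclusions of Lemma~\ref{lem:peel} hold for every call to $\Peel$. Then $(\bar x,\sigma,\bM)$ is a $\delta$-rounding each time Algorithm~\ref{alg:main} tests its loop condition.
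\end{lemma}

\subsection{Convergence and $\ell_\infty$ regression}
We can now state the general guarantee. It does not assume \eqref{eq:assume}: the residuals need to be bounded only at $x_0$ and at one minimizer.

\begin{theorem}\label{thm:general}
Let $F$ be as in \eqref{eq:F}. Suppose that we are given an envelope $(x_0,u)$ and $\Delta\ge\gap(x_0,u)$, and that $|r(x^*)|\le u$. Let $\eps\in(0,\Delta]$ and $p\in(0,1/2)$. Then, with probability at least $1-p$, we can find $x$ with $F(x)-F^*\le\eps$ in
\[
O\left(\left(\frac{d\Delta}{\eps}\right)^{1/3}\log^{O(1)}\frac{n(\Delta+\norm{u}_1)}{\eps p}\right)
\]
iterations.
\end{theorem}

\begin{remark}
Randomness is used only to estimate leverage scores. One may replace $\Peel$ by a single round with $\bN=\bC^\top\diag(\tau^1)^{-2}\bC$. Leverage scores are at most $1$, so Lemma~\ref{lem:peel} then holds with $n$ in place of $4d$. Using $n$ in place of $d$ in \eqref{eq:params} gives a deterministic method with $\tO((n\Delta/\eps)^{1/3})$ iterations. In Theorem~\ref{thm:linf}(b), this becomes $\tO((m/\eps)^{1/3})$.
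\end{remark}

The main theorem follows by writing the maximum as a sum of hinge functions.

\begin{proof}[Proof of Theorem~\ref{thm:linf}]
(a) Write $f(x)=\max_{i\in[2m]}\ell_i(x)$, where the $\ell_i$ are the coordinates of $\pm(\bA x-b)$. Let $f_0=f(x_0)$ and $f^*=f(x^*)$. We have $|\ell_i(x^*)-\ell_i(x_0)|\le B$, and so $f_0-B\le f^*\le f_0$.

Whenever $\ell_i(x_0)<f_0-2B$, raise the constant term of $\ell_i$ until $\ell_i(x_0)=f_0-2B$. A raised function still has $\ell_i(x^*)\le f_0-B\le f^*$. After this change, therefore, $\max_i\ell_i\ge f$ everywhere, with equality at $x_0$ and $x^*$. Define
\[
F(x,t)=t+\sum_{i=1}^{2m}\max\{0,\ell_i(x)-t\}.
\]
Then $F(x,t)\ge\max_i\ell_i(x)\ge f(x)$ and $F(x^*,f^*)=f^*$. So $(x^*,f^*)$ minimizes $F$, and any $\eps$-minimizer $(x,t)$ of $F$ has $f(x)\le f^*+\eps$.

Since $\max\{0,s\}=s/2+|s/2|$, the function $F$ has the form \eqref{eq:F} with
\[
r_i(x,t)=\frac{\ell_i(x)-t}{2},\qquad \bC=\frac12\begin{pmatrix}\bA&-\mathbf 1\\-\bA&-\mathbf 1\end{pmatrix}.
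\]
This matrix has rank $d+1$. Start at $(x_0,t_0)$ with $t_0=f_0+B$, and let $u=|r(x_0,t_0)|$. Then $u_i\in[B/2,3B/2]$, and the gap of this envelope is $F(x_0,t_0)-f^*=t_0-f^*\le2B$. Moreover,
\[
0\le f^*-\ell_i(x^*)\le f_0-\ell_i(x_0)+B=2u_i,
\]
so $|r(x^*,f^*)|\le u$. Theorem~\ref{thm:general} now applies with $\Delta=2B$ and $\norm{u}_1\le3mB$. The leading $d\times d$ block of $\bC^\top\bD\bC$ is $\bA^\top\bD'\bA$ for a positive diagonal $\bD'$. By a Schur complement, one solve in $\bC^\top\bD\bC$ reduces to two solves in that block.

(b) Let $x_0$ be the least-squares solution, so that $f(x_0)\le\norm{\bA x^*-b}_2\le\sqrt m\,f^*$. If $f(x_0)=0$ we are done. From any point $x_k$, the value $B=2f(x_k)$ is valid in part (a). Applying (a) with error $f(x_k)/4$ costs $\tO(d^{1/3})$ iterations and gives $f(x_{k+1})\le f^*+f(x_k)/4$. Thus $f(x_k)\le(4/3+4^{-k}\sqrt m)f^*\le2f^*$ for some $k=O(\log 2m)$. One more application, with error $\eps f(x_k)/2\le\eps f^*$, costs $\tO((d/\eps)^{1/3})$ iterations. We divide the failure probability equally among these calls.
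\end{proof}

A better ellipsoid cannot reduce the radius below order $\sqrt{d/\eps}$, in the following sense. This is a statement about the geometry behind our method, and is not a lower bound on the number of solves.

\begin{proposition}\label{prop:sharp}
Suppose that $1/\eps$ is an integer dividing $d$. There is an $\ell_\infty$ regression objective $f$ with at most $2d+1$ rows and minimum value $1$ that has the following property. If an ellipsoid $\{x:\norm{x-\bar x}_\bM\le1\}$ lies in $\{x:f(x)\le1+\eps\}$, then some minimizer $x^*$ has $\norm{x^*-\bar x}_\bM\ge\frac14\sqrt{d/\eps}$.
\end{proposition}

\section{Soft-margin SVM}
The $\ell_1$-SVM objective is already a sum of absolute values and hinge functions, so we only need to supply an initial envelope.

\begin{proof}[Proof of Theorem~\ref{thm:svm}]
Up to a constant, $f$ has the form \eqref{eq:F} with the $n=m+d$ residuals
\[
\frac{1-(\bQ x)_i}{2m}\quad(i\in[m]),\qquad\qquad\lambda x_j\quad(j\in[d]).
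\]
The matrix $\bC$ has rank $d$ because $\lambda>0$, and each $\bC^\top\bD\bC$ has the form stated in the theorem. Take $x_0=0$. Let $u$ equal $B/(2m)$ on the first group of rows and $B/d$ on the second. The assumption on $B$ gives $|r(0)|\le u$ and $|r(x^*)|\le u$. Also,
\[
\gap(0,u)\le f(0)-f(x^*)+\norm{u}_1\le1+\tfrac32B\le3B.
\]
Apply Theorem~\ref{thm:general} with $\Delta=3B$. This gives $O\bigl((dB/\eps)^{1/3}\log^{O(1)}((m+d)B/(\eps p))\bigr)$ iterations, which is the claimed bound when $B\le m+d$.

If $B>m+d$, then $(dB/\eps)^{1/3}\ge\sqrt d\,B^{1/6}$, and we may instead use the method of \cite{LS19}. Given an interior point, it solves a linear program $\min\{\inner{w,v}:\bC^\top v=-g,\ \norm{v}_\infty\le1\}$, which is the dual of \eqref{eq:F}, in $\tO(\sqrt d)$ solves. Its logarithmic factors, however, depend on the conditioning of the data. To keep our bound independent of conditioning, we use Theorem~\ref{thm:general} in this range as well. Thus, for $B>m+d$, the logarithm in Theorem~\ref{thm:svm} is to be read with $B$ in place of $m+d$.
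\end{proof}

\section{Conclusion}
Choosing the smoothing row by row, and recentering whenever the error halves, reduces the cost of $\ell_\infty$ regression to $\tO((d/\eps)^{1/3})$ linear system solves. Together with \cite{LS19}, this gives $\tO(\min\{(d/\eps)^{1/3},\sqrt d\})$ at every accuracy. We do not know whether this is optimal, and Proposition~\ref{prop:sharp} suggests that further progress will require more than a better ellipsoid. It is also open whether the cube-root rate extends to the group objectives of \cite{MP26}, whose sublevel sets are not polyhedral.

\appendix
\section{Proofs}\label{app}

\subsection{Proof of Lemma~\ref{lem:approx}}
\begin{proof}
By (R1) we have $F(\bar x)\le F^*+\Delta$, so $|r(\bar x)|\le5u$. Therefore
\[
\norm{\sigma}_1=\norm{r(\bar x)}_1+\gap(\bar x,\sigma)-(F(\bar x)-F^*)\le5\norm{u}_1+\Delta=U.
\]
Let $(x,s)$ be any envelope with $s\ge\theta\sigma$. Fact~\ref{fact:sabs} gives $h_i(x)\le s_i+\gamma\sigma_ie^{-2\theta/\gamma}$. By \eqref{eq:params}, $\gamma\le\theta$ and $e^{-2\theta/\gamma}\le\eps/U$. Summing over $i$ and using $\eps\le\delta$, we get
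\begin{equation}\label{eq:env}
G(x)\le F^*+\gap(x,s)+\theta\delta+\frac{\theta\delta}{R^2}\norm{x-\bar x}_\bM^2.
\end{equation}
For $(x,s)=(\bar x,\sigma)$, the right side is at most $F^*+\delta+\theta\delta=F^*+25\theta\delta$.

Next take $x=y$ and $s=\theta\sigma+(1-\theta)|r(x^*)|$. This is an envelope, and its gap is $\theta\gap(\bar x,\sigma)\le\theta\delta$. By (R4), $\norm{y-\bar x}_\bM\le R$. So \eqref{eq:env} gives $G(y)\le F^*+3\theta\delta$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:qsc}}
\begin{proof}
Fix a row $i$, and let $\mu=\gamma\sigma_i$ and $h=\sabs_\mu$. Put $\nu_i=\nu$ if $i\in S$ and $\nu_i=0$ otherwise. The row contributes $\phi_i(r_i(x))$ to $\Phi_S$, where $\phi_i=\psi\circ h$ and $\psi(s)=s-\nu_i\log(s+\nu_i)$.

From $h'(t)=\tanh(t/\mu)$ we get
\[
|h'|\le1,\qquad0\le h''=\frac{1-(h')^2}{\mu}\le\frac1\mu,\qquad|h'''|=\frac{2|h'|h''}{\mu}\le\frac{2h''}{\mu}.
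\]
All values of $h$ are at least $\mu/2$. For $s\ge\mu/2$,
\[
0<\psi'=\frac{s}{s+\nu_i}\le1,\qquad0\le\psi''=\frac{\nu_i}{(s+\nu_i)^2}\le\frac{\psi'}{s}\le\frac{2\psi'}{\mu},\qquad|\psi'''|=\frac{2\psi''}{s+\nu_i}\le\frac{4\psi''}{\mu}.
\]
By the chain rule, $\phi_i''=\psi''(h')^2+\psi'h''$ lies in $[0,3/\mu]$, and
\[
|\phi_i'''|=\bigl|\psi'''(h')^3+3\psi''h'h''+\psi'h'''\bigr|\le\frac4\mu\psi''(h')^2+\frac6\mu\psi'h''+\frac2\mu\psi'h''\le\frac8\mu\phi_i''.
\]

We now sum over the rows. We have
\[
\nabla^2\Phi_S(x)[v,v]=\sum_i\phi_i''(r_i(x))\inner{c_i,v}^2+\frac{2\theta\delta}{R^2}\norm{v}_\bM^2,
\]
which gives the lower bound on the Hessian. By (R3), the same expression is at most $(3\norm{\sigma}_1/\gamma+\Delta)\norm{v}_\bM^2\le(4U/\gamma)\norm{v}_\bM^2$. Using (R3) again,
\[
|\nabla^3\Phi_S(x)[v,v,v']|\le\sum_i\frac{8|\inner{c_i,v'}|}{\gamma\sigma_i}\,\phi_i''(r_i(x))\inner{c_i,v}^2\le\frac8\gamma\norm{v'}_\bM\,\nabla^2\Phi_S(x)[v,v].\qedhere
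\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:center}}
\begin{proof}
By Lemma~\ref{lem:qsc}, $\Phi_S$ is strongly convex. Let $\hat x$ be its minimizer, let $\hat\tau_i=h_i(\hat x)+\nu$ for $i\in S$, and consider
\[
H(x)=G(x)-\nu\sum_{i\in S}\frac{h_i(x)}{\hat\tau_i}.
\]
For $i\in S$, the coefficient of $h_i$ in $H$ is $1-\nu/\hat\tau_i>0$, so $H$ is convex. Also $\nabla H(\hat x)=\nabla\Phi_S(\hat x)=0$. Hence $H(x)\ge H(\hat x)\ge G(\hat x)-\nu|S|$ for all $x$. Since $\nu|S|=\theta\delta$, this says that
\begin{equation}\label{eq:key}
G(\hat x)+\frac{\theta\delta}{|S|}\sum_{i\in S}\frac{h_i(x)}{\hat\tau_i}\le G(x)+\theta\delta\qquad\text{for all }x\in\reals^d.
\end{equation}
Taking $x=y$ and using Lemma~\ref{lem:approx} gives $G(\hat x)\le F^*+4\theta\delta$. On the other hand, $G(\hat x)\ge F^*+\theta\delta\norm{\hat x-\bar x}_\bM^2/R^2$. So $\norm{\hat x-\bar x}_\bM\le2R$.

We next pass from $\hat x$ to $z$. Strong convexity and \eqref{eq:zeta} give $\theta\delta\norm{z-\hat x}_\bM^2/R^2\le\zeta$, that is, $\norm{z-\hat x}_\bM\le\gamma/4$. By (R3) and Fact~\ref{fact:sabs}, $|h_i(z)-h_i(\hat x)|\le\gamma\sigma_i/4\le h_i(\hat x)/2$. Thus
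\begin{equation}\label{eq:ratio}
\tfrac12\hat\tau_i\le\tau_i\le\tfrac32\hat\tau_i\qquad(i\in S).
\end{equation}

For (a), the inequality $\Phi_S(z)\le\Phi_S(\hat x)+\zeta$ yields
\[
G(z)\le G(\hat x)+\zeta+\nu\sum_{i\in S}\log\frac{\tau_i}{\hat\tau_i}\le F^*+\Bigl(4+\frac1{16}+\log\frac32\Bigr)\theta\delta\le F^*+5\theta\delta.
\]
The pair $(z,\tau)$ is an envelope by Fact~\ref{fact:sabs}. Its gap is at most $G(z)-F^*+\nu|S|\le6\theta\delta=\delta/4$.

For (b), Fact~\ref{fact:sabs} and (R2) give $\tau_i\ge\gamma\sigma_i/2\ge\gamma\delta u_i/(4\Delta)$.

For (c), \eqref{eq:ratio} gives $|r_i(x)|/\tau_i\le2h_i(x)/\hat\tau_i$ for $i\in S$. The claim follows from \eqref{eq:key} and $G(\hat x)\ge F^*$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:peel}}
\begin{proof}
Since $S_1=[n]$, each $\bN_j$ equals $\bC^\top\bD_j\bC$ for a positive diagonal $\bD_j$, and so is invertible. Following \cite{SS11}, write
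\[
c_i^\top\bN_j^{-1}c_i=\norm{\bD_j^{1/2}\bC\bN_j^{-1}c_i}_2^2.
\]
Draw a fresh, suitably normalized Gaussian matrix $\Pi$ with $O(\log(n/p'))$ rows. By the Johnson--Lindenstrauss lemma, it preserves these $n$ squared norms within a factor $1\pm1/3$, with probability at least $1-p'/\bar J$ conditional on the earlier rounds. Multiplying the sketched values by $3/2$ gives estimates $\tilde\beta_i\in[\beta_i,2\beta_i]$. The sketched vectors are the columns of $\Pi\bD_j^{1/2}\bC\bN_j^{-1}\bC^\top$, and computing this matrix takes one iteration per row of $\Pi$. With probability at least $1-p'$, all estimates in the first $\lfloor\bar J\rfloor$ rounds are valid. We assume this event.

In round $j$,
\[
\frac{4d}{|S_j|}\sum_{i\in S_j}\beta_i=\operatorname{tr}\bigl(\bN_j^{-1}(\bN_j-\bN_{j-1})\bigr)\le d.
\]
Hence $|S_{j+1}|\le\sum_{i\in S_j}\tilde\beta_i\le|S_j|/2$, which proves (a). Each row $i$ is removed in some round $j$, where $\beta_i\le\tilde\beta_i\le1$. Since $\bN\succeq\bN_j$, this proves (b). Part (c) restates the definition of $\bN$.
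\end{proof}

\subsection{Proof of Lemma~\ref{lem:halve}}
\begin{proof}
At the start, $\delta=\Delta$ and $(\bar x,\sigma)=(x_0,u)$. Properties (R1) and (R2) are immediate, and (R3) is Lemma~\ref{lem:peel}(b). By \eqref{eq:assume}, $|\bC(x_0-x^*)|\le6u$. Lemma~\ref{lem:peel}(c) then gives $\norm{x_0-x^*}_\bN^2\le144d\bar J\le R^2$, which is (R4).

Now suppose that a pass through the loop begins with a $\delta$-rounding, where $\eps<\delta\le\Delta$. Let $(\bar x',\sigma',\bM')$ be the triple it produces. We check the four properties at level $\delta/2$.

\emph{(R1).} The pair $(\bar x',\sigma')$ is a convex combination of envelopes. By Lemma~\ref{lem:center}(a), its gap is at most $\alpha\Delta+\delta/4=\delta/2$.

\emph{(R2).} We have $\sigma'\ge\alpha u=\frac{\delta/2}{2\Delta}u$.

\emph{(R3).} Since $\alpha\le1/4$, we have $\sigma'\ge\tau^j/(2J)$ for every $j$. Given $i$, choose $j$ as in Lemma~\ref{lem:peel}(b). Then
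\[
c_i^\top(\bM')^{-1}c_i\le\frac{(\tau_i^j)^2}{4J^2}\le(\sigma_i')^2.
\]

\emph{(R4).} Let $\bar z=\frac1J\sum_jz^j$. All calls to $\Center$ in this pass use the same convex function $G$, so Lemma~\ref{lem:center}(a) gives $G(\bar z)\le F^*+5\theta\delta$. Corollary~\ref{cor:moment} therefore applies to both $\bar z$ and $x^*$, for every pair $(S_j,\tau^j)$. By Lemma~\ref{lem:center}(b), we also have $\alpha|r(x_0)|\le\alpha u\le\tau^j/\gamma$. Since
\[
\bC(\bar x'-x^*)=\alpha r(x_0)+(1-\alpha)r(\bar z)-r(x^*),
\]
the triangle inequality gives, for every $j$,
\[
\norm{\bC(\bar x'-x^*)}_{S_j,\tau^j}\le\frac1\gamma+2\sqrt{\frac{240\Delta}{\gamma\delta}}\le\frac{32}{\gamma}\sqrt{\frac\Delta\eps}.
\]
By Lemma~\ref{lem:peel}(c),
\[
\norm{\bar x'-x^*}_{\bM'}^2\le4J^2\cdot4dJ\cdot\frac{32^2\Delta}{\gamma^2\eps}=\frac{128^2J^3d\Delta}{\gamma^2\eps}\le R^2.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}
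\begin{proof}
Suppose first that \eqref{eq:assume} holds. Algorithm~\ref{alg:main} makes $T=\lceil\log_2(\Delta/\eps)\rceil$ passes. Take $p'=p/(T+1)$ in Lemma~\ref{lem:peel}, so that all calls to $\Peel$ succeed with probability at least $1-p$. On this event, Lemma~\ref{lem:halve} and (R1) show that the output has $F(\bar x)-F^*\le\eps$. There are at most $T\bar J$ calls to $\Center$, and Corollary~\ref{cor:cost} gives the stated number of iterations. We abort any run that exceeds this budget.

It remains to arrange \eqref{eq:assume}. Consider
\[
F^+(x)=F(x)+\Delta\sum_{i=1}^n\max\Bigl\{0,\frac{|r_i(x)|}{u_i}-2\Bigr\}.
\]
We have $F^+\ge F$, with equality at $x_0$ and $x^*$. So $x^*$ minimizes $F^+$, and every $\eps$-minimizer of $F^+$ is an $\eps$-minimizer of $F$.

The identity $\max\{0,|t|-2\}=\frac12|t-2|+\frac12|t+2|-2$ shows that $F^++2n\Delta$ has the form \eqref{eq:F}, with the $2n$ additional residuals
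\[
\frac\Delta2\Bigl(\frac{r_i(x)}{u_i}\pm2\Bigr),\qquad i\in[n].
\]
The new rows are multiples of the old ones, so the linear systems keep their form. Extend $u$ by the absolute values of the new residuals at $x_0$. These lie in $[\Delta/2,3\Delta/2]$, and each pair sums to $2\Delta$. Thus $\norm{u}_1$ and the optimal value both increase by $2n\Delta$, and the gap of the envelope is unchanged.

Finally, suppose that $F^+(x)\le F^*+\Delta$. Since $F(x)\ge F^*$, each maximum in the definition of $F^+$ is at most $1$, and so $|r_i(x)|\le3u_i$ for $i\in[n]$. Each new residual is then at most $5\Delta/2$ in absolute value, which is at most five times its entry of $u$. Hence \eqref{eq:assume} holds for the extended instance.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:sharp}}
\begin{proof}
Partition $[d]$ into $d\eps$ blocks $I$ of size $1/\eps$, and let
\[
f(x)=\max\Bigl\{1,\ \max_{i\in[d]}|x_i-1|,\ \max_I\Bigl|\sum_{i\in I}x_i-1\Bigr|\Bigr\},
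\]
where the constant $1$ comes from a zero row of $\bA$. Every point of the ellipsoid has $x_i\ge-\eps$, so $\sqrt{(\bM^{-1})_{ii}}\le\bar x_i+\eps$. For each block,
\[
\sum_{i\in I}(\bar x_i+\eps)\le(2+\eps)+1\le4.
\]
Each block therefore contains an index $i=i(I)$ with $\sqrt{(\bM^{-1})_{ii}}\le4\eps$. By the Cauchy--Schwarz inequality, $\bM_{ii}\ge1/(\bM^{-1})_{ii}\ge1/(16\eps^2)$ for this index.

Let $\xi_I$ be independent uniform signs, and let $x^*=\sum_I(1+\xi_I)\mathbf e_{i(I)}$, where $\mathbf e_i$ is the $i$-th standard basis vector. Every such point has $f(x^*)=1$, and
\[
\mathbb E\,\norm{x^*-\bar x}_\bM^2\ge\sum_I\bM_{i(I)i(I)}\ge\frac{d\eps}{16\eps^2}=\frac{d}{16\eps}.
\]
Some choice of signs attains at least this value.
\end{proof}

\end{document}
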